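\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\mathbf e}
\newcommand{\lks}[1]{\lambda^{\rm KS}_{#1}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title{Factor of iid thresholds for the hard-core model on regular trees
via controlled partial observation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract}. We study when the hard-core Markov chain on the
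$d$-regular tree is a factor of iid. For $d=3,4,5,6$ we prove that the threshold
is the Kesten--Stigum value, and that this is also the reconstruction threshold.
In every degree the chain is a factor of iid for fugacities below
$15.67\ldots$, the best constant independent of $d$. Consequently the threshold
density is asymptotic to $(\log d)/d$. In the same ranges, local algorithms
sample the hard-core model on random regular graphs up to an arbitrarily small
fraction of the vertices. The proof treats the chain as a hidden signal, observed
by sensors which are switched on in one sparse set at a time. The filter responds
to each sensor by a conditional covariance times a noise increment. These
responses add in squares, which yields pathwise uniqueness for invariant
solutions far outside the range of Gibbs uniqueness.

\section{Introduction}
Let $\T$ be the $d$-regular tree, $d\ge3$, and put $k=d-1$. For
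$\alpha\in(0,\frac12)$ let $X=(X_v)$ be the Markov chain indexed by $\T$, with
states $0$ and $1$, such that for neighbours $v,w$
\begin{equation}\label{hc}
\PP(X_v=1)=\alpha,\qquad \PP(X_w=1\mid X_v=1)=0,\qquad
\PP(X_w=1\mid X_v=0)=\frac{\alpha}{1-\alpha}.
\end{equation}
Its occupied vertices form an independent set. Its law is a Gibbs measure of the
hard-core model with fugacity
\begin{equation}\label{fug}
\lambda=\lambda(\alpha)=\frac{\alpha(1-\alpha)^{d-1}}{(1-2\alpha)^d},
\end{equation}
an increasing function of $\alpha$. We ask when $X$ is a \emph{factor of iid},
that is, an equivariant function of independent labels on the vertices.

The question of which tree-indexed Markov chains are factors of iid was put
forward by Lyons \cite{Ly}, with the Ising chain as the main example. If
$\vartheta$ is a nontrivial eigenvalue of the transition matrix, a necessary
condition is $k\vartheta^2\le1$; see \cite{Ly,BSV}. This is the bound of Kesten
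and Stigum \cite{KS}. For \eqref{hc} it reads $\alpha\le1/(1+\sqrt k)$, or
\begin{equation}\label{ks}
\lambda\le\lks d:=k^{-1/2}\big(1-k^{-1/2}\big)^{-d}.
\end{equation}
Nam, Sly and Zhang \cite{NSZ} proved that the Ising chain is a factor when
$|\vartheta|\le c/\sqrt k$ and $d$ is large, by constructing a strong solution of
an infinite system of stochastic differential equations. We also recall a 2026
announcement, attributed to OpenAI, of the sharp threshold for the zero-field
Ising chain. We have not been able to consult it, its method may overlap with
Section 3, and we claim no novelty for that model.

The hard-core chain behaves differently, because \eqref{ks} is far from sufficient
in large degree. Following Gamarnik and Sudan \cite{GS}, Rahman and Vir\'ag
\cite{RV} showed that factor of iid independent sets have density at most
$(1+o(1))(\log d)/d$. On the positive side, coupling from the past applies in the
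range of Gibbs uniqueness, which ends at $\lambda=k^k/(k-1)^{k+1}$ \cite{Ke}, that
is, at density about $1/d$. The closest result beyond that range which we know is
that of Chen, Chen, Chen, Yin and Zhang \cite{CCCYZ}. They prove rapid mixing on
random regular graphs for $\lambda=O(d^{-1/2})$, which corresponds to half of the
density $(\log d)/d$. To our knowledge the factor of iid threshold was not known
in any degree, nor to leading order as $d\to\infty$. For the related
reconstruction problem see \cite{BW,BST}, and Martin \cite{Ma}, who proved
non-reconstruction in all degrees for $\lambda\le e-1$.

Our approach has a parallel in the work of Li, Liang and Mi \cite{LLM} on partially
observed mean-field control. They write the filter as a ratio of expectations
under a reference measure and differentiate it with respect to the density. For
an observation drift $\phi(x)h_1(u)$ they find that a change of the control on a
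small set moves the filter, to leading order, by a conditional covariance
multiplied by a stochastic integral over that set. A similar mechanism appears here, with a
spike in space in place of a spike in time. The chain is observed through
\begin{equation}\label{obs}
dY^v_t=u_v\,\e_{X_v}\,dt+dW^v_t,\qquad Y^v_0=0,\qquad u_v=\mathbf 1_E(v),
\end{equation}
where $\e_a$ is the unit vector of the state $a$, the $W^v$ are independent
Brownian motions, and $E$ is a sparse set of vertices. The covariances need not be
summable. But they multiply orthogonal noises, so only their squares have to be
summed.

Observing a measure through Gaussian noise is Eldan's stochastic localization
\cite{El,CE}, and its use for constructing factors is due to \cite{NSZ}. Three
further steps are needed here. First, we take as unknowns the conditional laws of
the edges, and prove a square-summable Lipschitz estimate for the covariances in
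these variables. Second, an observed vertex can acquire an arbitrarily large
effective fugacity. We therefore keep $E$ sparse, learn its spins completely, and
only then pass to the next set. Third, we construct a potential function which
controls the squared influences up to the optimal fugacity. Potential functions
are a standard tool for correlation decay \cite{LLY}, and the related property of
spectral independence on trees was proved for $\lambda<e^2$ in \cite{CYYZ}.

Our main result, Theorem \ref{main}, says that $X$ is a factor of iid whenever
$\lambda<\lks{\min(d,6)}$, where
\[
\lks3=28.14\ldots,\qquad \lks4=18.09\ldots,\qquad \lks5=16,\qquad
\lks6=15.67\ldots
\]
This determines the threshold for $d\le6$ and, together with \cite{RV}, the
threshold density to leading order for large $d$. Theorem \ref{rrg} gives the
consequences for random regular graphs. We do not treat the critical values
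themselves, and for fixed $d\ge7$ the exact threshold remains open.

Section 2 contains the notation and some facts about Markov fields. Section 3
shows that the observation \eqref{obs} is a function of its innovation and of the
initial data. In Section 4 we iterate this result and apply it to the hard-core
chain. The Appendix treats the simpler case of positive interactions.

\section{Preliminaries}
We write $V$ for the vertex set of $\T$, $|v-w|$ for the distance, and $B_n$ for
the ball of radius $n$ about a fixed vertex $o$. Paths do not backtrack. A random
object is \emph{invariant} if its law is preserved by all automorphisms of $\T$.
The total variation distance is $\|\nu-\nu'\|=\sup_C|\nu(C)-\nu'(C)|$.

\begin{definition}
A process on $V$ is a factor of iid if it has the law of $\Psi(\xi)$, where
$\xi=(\xi_v)_{v\in V}$ is iid with values in a standard Borel space, and $\Psi$ is
measurable and commutes almost surely with every automorphism.
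\end{definition}

In particular, $X$ is a factor if $(X,\xi)$ is invariant and $X$ is
$\sigma(\xi)$-measurable up to null sets. A \emph{local function} is a measurable
function of the labels in some ball $B_\rho$ which is unchanged by the
automorphisms of the ball. By martingale convergence, the value at $o$ of a
finite-valued factor is a limit in probability of local functions.

The automorphisms act transitively on the paths $\gamma=(v_0,\dots,v_n)$ of length
$n$. Exactly $k^{n-1}$ of these paths have a prescribed oriented edge as their
$i$-th step. Hence, for an invariant family $T(\gamma)\ge0$ and neighbours $v,w$,
\begin{equation}\label{mt}
\E\sum_{\gamma:\,(v_{i-1},v_i)=(v,w)}T(\gamma)
\quad\text{does not depend on } i\in\{1,\dots,n\}.
\end{equation}

Let $S$ be a set of $q<\infty$ states. A probability $\pi$ on $S^V$ is a
\emph{Markov field} if, for every $v$, the configurations on the components of
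$\T\setminus\{v\}$ are independent given $X_v$. Put $s_\pi(v,v)=1$ and, for
$w\ne v$,
\[
s_\pi(v,w)=\max_{a,b}\big\|\pi(X_w\in\cdot\mid X_v=a)-\pi(X_w\in\cdot\mid X_v=b)\big\|,
\]
where $a,b$ range over the states of positive probability at $v$. This is a
Dobrushin coefficient, so along a path
\begin{equation}\label{sub}
s_\pi(v_0,v_n)\le s_\pi(v_0,v_i)\,s_\pi(v_i,v_n).
\end{equation}
Let $\mathcal G_K$ be the set of Markov fields such that
\begin{equation}\label{GK}
\sum_{w\in V}\big(|v-w|+2\big)\,s_\pi(v,w)^2\le K\qquad\text{for all }v\in V.
\end{equation}
This set is weakly closed. Indeed, the Markov property is a family of polynomial
identities between cylinder probabilities, and $s_\pi(v,w)$ is lower
semicontinuous in $\pi$.

For a bounded function $F$ define
$\theta_\pi(F,v)=\Cov_\pi(F,\e_{X_v})\in\mathbb R^q$. This is the derivative of the
Bayes ratio with respect to the density:
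\[
\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}
\frac{\pi\big((1+\varepsilon z\cdot\e_{X_v})F\big)}{\pi(1+\varepsilon z\cdot\e_{X_v})}
=z\cdot\theta_\pi(F,v),\qquad z\in\mathbb R^q.
\]
Suppose that $0\le F\le1$ depends only on the spins in $A$, a vertex or an edge,
and let $w$ be the vertex of $A$ nearest to $v$. For a Markov field we may replace
$\e_{X_v}$ by its conditional mean given $X_w$, so
\begin{equation}\label{th}
|\theta_\pi(F,v)|^2\le q\,s_\pi(w,v)^2 .
\end{equation}

Now let $M$ be a transition matrix on $S$, reversible for a positive probability
vector $p$, and let $\mu$ be the law of the corresponding chain $X$ on $\T$. Put
$\psi(a,b)=M(a,b)/p(b)$ and $\psi\eta(a)=\sum_b\psi(a,b)\eta(b)$. For probability
vectors $\eta,\eta_1,\dots,\eta_k\in\mathcal P(S)$ define
\[
\kappa(\eta)=\max_{a,b}\Big\|\frac{\psi(a,\cdot)\eta(\cdot)}{\psi\eta(a)}
-\frac{\psi(b,\cdot)\eta(\cdot)}{\psi\eta(b)}\Big\|,\qquad
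\Phi(\eta_1,\dots,\eta_k)(a)\propto p(a)\prod_{i=1}^k\psi\eta_i(a).
\]
The maximum is over states with nonzero denominators. The probability vector
$\Phi$ is defined whenever the right-hand side is not identically zero.

A \emph{tilt} of $\mu$ is a probability $\pi=L\mu/\mu(L)$ with
$L=\prod_v\ell_v(X_v)$, where $\ell_v\ge0$ and $\ell_v\equiv1$ outside a finite
set. It is a Markov field. For neighbours $v,w$, let $\eta_{vw}$ be the law of
$X_w$ under the tilt which retains only the factors on the side of $w$ of the edge
$vw$. Bayes' formula gives
\begin{equation}\label{bp}
\eta_{vw}(a)\propto\ell_w(a)\,p(a)\prod_{w'\sim w,\;w'\ne v}\psi\eta_{ww'}(a),\qquad
\pi(X_w=b\mid X_v=a)=\frac{\psi(a,b)\eta_{vw}(b)}{\psi\eta_{vw}(a)} .
\end{equation}
In particular $s_\pi(v,w)\le\kappa(\eta_{vw})$. We call $w$ \emph{neutral} if
$\ell_w\equiv1$, \emph{pinned} if $\ell_w$ is the indicator of one state, and
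\emph{active} otherwise.

\section{Strong solvability of the state-observation dynamics}
In this section $X$ is any chain as above which satisfies the following condition.

\medskip\noindent\textbf{Assumption (H)}: There are $r\in(0,1)$, $C_0<\infty$ and a
function $\varphi:\mathcal P(S)\to[1,C_0]$ such that
\[
\kappa(\eta)^2\sum_{i=1}^k\varphi(\eta_i)\le r\,\varphi(\eta)
\qquad\text{whenever }\eta=\Phi(\eta_1,\dots,\eta_k).
\]

Assumption (H) says nothing about active vertices. We first show that they are
harmless when they are far apart. A set is \emph{$D$-separated} if distinct points
of it are at distance at least $D$.

\begin{lemma}\label{decay}
Put $C_1=kC_0/r$. Let $\pi$ be a tilt such that every path $(v,v_1,\dots,v_n)$ has at
most $N$ active vertices among $v_1,\dots,v_n$. Then
\begin{equation}\label{sphere}
\sum_{w:\,|v-w|=n}s_\pi(v,w)^2\le d\,C_0\,C_1^N r^n .
\end{equation}
Consequently there are $D$ and $K$ such that every tilt whose active vertices are
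$D$-separated belongs to $\mathcal G_K$.
\end{lemma}
\begin{proof}
Put $c_w=C_1$ if $w$ is active and $c_w=1$ otherwise. For all neighbours $v',w$,
\[
\kappa(\eta_{v'w})^2\sum_{w'\sim w,\;w'\ne v'}\varphi(\eta_{ww'})\le r\,c_w\,\varphi(\eta_{v'w}).
\]
For neutral $w$ this is (H). For pinned $w$ the vector $\eta_{v'w}$ is a point mass,
so $\kappa$ vanishes. For active $w$ the left side is at most $kC_0$. Summing over
the last vertex of the path, we see that
\[
\sum_{(v=v_0,v_1,\dots,v_{n+1})}\varphi(\eta_{v_nv_{n+1}})
\prod_{i=1}^n\frac{\kappa(\eta_{v_{i-1}v_i})^2}{r\,c_{v_i}}
\]
is nonincreasing in $n$. It is at most $dC_0$ for $n=0$. Since $\varphi\ge1$,
\eqref{sphere} follows from \eqref{sub} and \eqref{bp}. In the $D$-separated case
we may take $N=1+n/D$, and it suffices to choose $D$ with $rC_1^{1/D}<1$.
\end{proof}

We fix these $D$ and $K$. Let $R$ and $E$ be disjoint random subsets of $V$, with
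$E$ $D$-separated. Let $(W^v)_{v\in V}$ be independent $q$-dimensional Brownian
motions, and suppose that $(R,E)$, $X$ and $W$ are independent. The spins in $R$
are already known, and those in $E$ are observed by \eqref{obs}. Set
\[
Z=(R,E,X|_R),\qquad \mathcal F_t=\sigma(Z;\,Y_s,\ s\le t),\qquad
\pi_t=\PP(X\in\cdot\mid\mathcal F_t),
\]
and define the innovation by
\begin{equation}\label{inn}
I^v_t=Y^v_t-u_v\int_0^t m^v_s\,ds,\qquad m^v_s=\pi_s(\e_{X_v}).
\end{equation}

\begin{proposition}\label{filter}
There is a Borel map $\Pi$ with values in $\mathcal G_K$ such that $\Pi(Z,Y_t)$ is a
version of $\pi_t$ for every $t$. The $I^v$ are independent
$(\mathcal F_t)$-Brownian motions. For every function $F$ of the spins on an edge
and every $t$,
\begin{equation}\label{fkk}
\pi_t(F)=\pi_0(F)+\sum_{v\in V}u_v\int_0^t\theta_{\pi_s}(F,v)\cdot dI^v_s
\quad\text{a.s.},
\end{equation}
where the series converges in $L^2$.
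\end{proposition}
\begin{proof}
We condition on $(R,E)$. Let $\pi^n_t$ be the conditional law of $X$ given the spins
in $R\cap B_n$ and the observations in $E\cap B_n$ up to time $t$. Consider the
reference measure under which these finitely many observations are Brownian
motions independent of $X$. The density of $\PP$ with respect to it is
\[
L^n_t=\prod_{v\in E\cap B_n}\exp\big(Y^v_t\cdot\e_{X_v}-t/2\big).
\]
By Bayes' formula $\pi^n_t$ is a tilt, pinned on $R\cap B_n$, with active vertices
in $E$. Thus it lies in $\mathcal G_K$ and is a Borel function of $(Z,Y_t)$.
It\^o's formula for the Bayes ratio gives the usual filtering equation \cite{FKK}:
\begin{equation}\label{fkkn}
d\pi^n_t(F)=\sum_{v\in E\cap B_n}\theta_{\pi^n_t}(F,v)\cdot
\big(dY^v_t-\pi^n_t(\e_{X_v})\,dt\big).
\end{equation}

The processes $Y^v=W^v$, $v\notin E$, carry no information on $X$. Hence
$\pi^n_t\to\pi_t$ weakly, almost surely, by martingale convergence. Define $\Pi$ as
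this limit where it exists, and as $\mu$ elsewhere. Its values lie in the closed set
$\mathcal G_K$. We use this version from now on.

The coordinates of the $I^v$ are continuous $(\mathcal F_t)$-martingales with the
same brackets as those of the $W^v$. L\'evy's theorem gives the second assertion.
Likewise, the integrators in \eqref{fkkn} are independent Brownian motions in the
filtration defining $\pi^n$.

For fixed $v$, the integral in \eqref{fkkn} converges in $L^2$ to the one in
\eqref{fkk}. To see this, write $dY^v=\e_{X_v}dt+dW^v$ and use bounded convergence.
By \eqref{GK}, \eqref{th} and It\^o's isometry, the sum of the terms with
$v\notin B_l$ has second moment $O(t/l)$, both in \eqref{fkk} and, uniformly in $n$,
in \eqref{fkkn}. Letting $n\to\infty$ and then $l\to\infty$ proves \eqref{fkk}.
\end{proof}

A Markov field is determined by its edge marginals, so \eqref{fkk} is a closed
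system. The next lemma is the Lipschitz estimate for its coefficients. For two
Markov fields $\pi,\pi'$, let $\Delta(vw)$ be the total variation distance between
their marginals on the edge $vw$.

\begin{lemma}\label{cov}
Let $(v_0,\dots,v_n)$ be a path, $n\ge1$. Let $F=F(X_{v_0},X_{v_1})$ and
$G=G(X_{v_n})$ take values in $[0,1]$. Put $a_1=1$ and $a_i=s_\pi(v_{i-1},v_1)$ for
$i\ge2$. Then
\[
\big|\Cov_\pi(F,G)-\Cov_{\pi'}(F,G)\big|
\le6\sum_{i=1}^n a_i\,\Delta(v_{i-1}v_i)\,s_{\pi'}(v_i,v_n).
\]
\end{lemma}
\begin{proof}
Put $f_0=F$ and $f_i=\pi(F\mid X_{v_i})$ for $1\le i\le n$. Put $g_n=G$ and
$g_i=\pi'(G\mid X_{v_i})$ for $1\le i<n$. On states of probability zero, give each
conditional expectation one of the values which it already takes. By the Markov
property and \eqref{sub},
\[
\osc f_{i-1}\le a_i,\qquad \osc f_i\le a_i,\qquad \osc g_i\le s_{\pi'}(v_i,v_n).
\]
The Markov property also gives
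\begin{align*}
\Cov_\pi(f_{i-1},g_i)&=\Cov_\pi(f_i,g_i)\quad(1\le i\le n),
&\Cov_\pi(f_n,g_n)&=\Cov_\pi(F,G),\\
\Cov_{\pi'}(f_i,g_{i+1})&=\Cov_{\pi'}(f_i,g_i)\quad(1\le i<n),
&\Cov_{\pi'}(f_0,g_1)&=\Cov_{\pi'}(F,G).
\end{align*}
With $\delta=\Cov_\pi-\Cov_{\pi'}$ we therefore have the telescoping identity
\[
\delta(F,G)=\sum_{i=1}^n\delta(f_{i-1},g_i)-\sum_{i=1}^{n-1}\delta(f_i,g_i).
\]
The functions in the $i$-th term of either sum depend only on the edge
$v_{i-1}v_i$. For such functions
$|\delta(f,g)|\le3\Delta(v_{i-1}v_i)\osc f\,\osc g$, as one sees by normalizing them
to take values in $[0,1]$. The lemma follows.
\end{proof}

\begin{theorem}\label{strong}
Under Assumption (H), suppose that $(R,E)$ is invariant. Then $(Y_s)_{s\le t}$ is
almost surely a measurable function of $Z$ and $(I_s)_{s\le t}$, for every $t$. In
particular, $X|_E$ is a measurable function of $(Z,I)$.
\end{theorem}
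\begin{proof}
We use the coupling of Yamada and Watanabe \cite{YW}. Let $Y,Y'$ be conditionally
independent copies of $Y$ given $(Z,I)$. The law of $(Z,I,Y)$ is invariant, and hence
so is that of $(Z,I,Y,Y')$.

The increments of $I$ after time $t$ are independent of $\mathcal F_t$. Thus the
conditional law of $(Y_s)_{s\le t}$ given $(Z,I)$ depends only on $Z$ and
$(I_s)_{s\le t}$. The same then holds for $(Y_s,Y'_s)_{s\le t}$. It follows that $I$
is still a family of Brownian motions in the filtration generated by $Z,Y,Y'$.

Both $\pi_t=\Pi(Z,Y_t)$ and $\pi'_t=\Pi(Z,Y'_t)$ satisfy \eqref{fkk}, and
$\pi_0=\pi'_0$. Fix an edge $vw$ and put $b(t)=\E[\Delta_t(vw)^2]$. We apply It\^o's
isometry to the indicators of the $q^2$ configurations on $vw$. Every vertex is the
endpoint of exactly one path whose first edge is $vw$, in one of its two
orientations. Lemma \ref{cov}, the Cauchy--Schwarz inequality and invariance give
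\[
b(t)\le C\int_0^t\sum_{n\ge1}\sum_{i=1}^n\E\sum_{\gamma:\,(v_0,v_1)=(v,w)}
n\,a_i^2\,\Delta_s(v_{i-1}v_i)^2\,s_{\pi'_s}(v_i,v_n)^2\,ds,
\]
where $\gamma$ has length $n$, the $a_i$ are computed from $\pi_s$, and $C$ depends
only on $q$.

By \eqref{mt} we may replace the condition $(v_0,v_1)=(v,w)$ by
$(v_{i-1},v_i)=(v,w)$. The factor $\Delta_s(vw)^2$ is then common to all terms. Use
$n\le i\,(n-i+2)$ and sum separately over the two ends of the path. By \eqref{GK},
the sum of $(n-i+2)s_{\pi'_s}(w,v_n)^2$ over the ends beyond $w$ is at most $K$.
The sum of $i\,a_i^2$ over the ends before $v$ is at most $1+kK$, because for
$i\ge2$ the vertex $v_1$ is at distance $i-2$ from $v$ and there are $k$ choices of
$v_0$. Both bounds are deterministic. Hence
\[
b(t)\le CK(1+kK)\int_0^tb(s)\,ds,
\]
and $b\equiv0$ by Gronwall's lemma. Now \eqref{inn} gives $Y=Y'$. Two conditionally
independent copies can coincide only if the conditional law is a point mass, which
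proves the first assertion. Finally, $\e_{X_v}=\lim_{t\to\infty}Y^v_t/t$ for $v\in E$.
\end{proof}

\section{The factor of iid problem}
\subsection{Choice of the controls}
Let $(\zeta^j_v)_{j\ge1,\,v\in V}$ be independent uniform variables. Put
$R_1=\emptyset$ and
\[
E_j=\big\{v\notin R_j:\ \zeta^j_v>\zeta^j_w\text{ whenever }0<|v-w|\le D\big\},
\qquad R_{j+1}=R_j\cup E_j .
\]
Each $E_j$ is $D$-separated, and
\begin{equation}\label{geom}
\PP(v\notin R_j)\le(1-|B_D|^{-1})^{j-1}.
\end{equation}
In stage $j$ we use the model of Section 3 with $(R_j,E_j)$ and a new family $W^j$ of
Brownian motions. Here $X,\zeta,W^1,W^2,\dots$ are independent. The objects of this
stage are denoted by $u^j,Z^j,Y^j,\pi^j,m^j,I^j$. Our labels will be
\[
\xi_v=(\zeta^j_v,I^{j,v})_{j\ge1}.
\]
At an observed vertex we can estimate $X_v$ by the largest coordinate of $Y^v_t$. A
Gaussian tail bound then gives
\begin{equation}\label{err}
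\E\big[u_v|\e_{X_v}-m^v_t|^2\big]\le2q\,e^{-t/4}\,\E[u_v].
\end{equation}
Recall that \emph{non-reconstruction} means that the conditional law of $X_o$ given
the spins at distance $n$ from $o$ tends to $p$ in probability.

\begin{theorem}\label{general}
Under Assumption (H), the labels $\xi_v$ are iid and $X$ is almost surely a
measurable function of $\xi$. In particular $X$ is a factor of iid. Moreover,
non-reconstruction holds.
\end{theorem}
\begin{proof}
Conditionally on $(\zeta,W^1,\dots,W^{j-1})$, the sets $R_j,E_j$ are deterministic.
By Proposition \ref{filter}, $I^j$ is then a family of independent Brownian motions,
independent of $X|_{R_j}$. The earlier innovations are functions of
$(\zeta,W^1,\dots,W^{j-1},X|_{R_j})$. Thus $I^j$ is independent of
$(\zeta,I^1,\dots,I^{j-1})$, and $\xi$ is iid. By Theorem \ref{strong} and induction,
$X|_{R_{j+1}}$ is a function of $(\zeta,I^1,\dots,I^j)$. The sets $R_j$ exhaust $V$ by
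\eqref{geom}, and $(X,\xi)$ is invariant. Hence $X$ is a factor of iid.

For the last assertion take $R=\emptyset$, let $E$ be the sphere of radius $n$, and
put $F=\mathbf 1_{\{X_o=a\}}$. Equation \eqref{fkkn} holds for any finite set of
sensors. Letting $t\to\infty$ in it gives
\[
\Var\big(\mu(F\mid X|_E)\big)=\int_0^\infty\sum_{v\in E}\E|\theta_{\pi_t}(F,v)|^2\,dt .
\]
On $[0,T]$ we use \eqref{th} and \eqref{sphere} with $N=1$. On $[T,\infty)$ we use
the Cauchy--Schwarz inequality and \eqref{err}. The variance is at most
$C(Tr^n+d^ne^{-T/4})$, which tends to zero for $T=8n\log d$.
\end{proof}

\subsection{An entropy identity}
The result of this subsection is needed only for finite graphs. It is a version on
the tree of Duncan's formula \cite{Du}. Let $\Ent_A(\pi)$ be the entropy of the
marginal of $\pi$ on $A$. For a neighbour $o'$ of $o$, the Bethe entropy is
\[
\mathcal B(\pi)=\frac d2\Ent_{\{o,o'\}}(\pi)-(d-1)\Ent_{\{o\}}(\pi),
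\qquad h=\mathcal B(\mu).
\]

\begin{proposition}\label{entropy}
Under Assumption (H),
\[
h=\frac12\sum_{j\ge1}\int_0^\infty\beta(j,t)\,dt,\qquad\text{where }\
\beta(j,t)=\E\big[u^j_o\,|\e_{X_o}-m^{j,o}_t|^2\big].
\]
\end{proposition}
\begin{proof}
Fix a stage. Let $J_\pi(A,v)$ be the sum of the variances under $\pi$ of the
coordinates of $\pi(\e_{X_v}\mid X|_A)$. For a vertex or an edge $A$, apply It\^o's
formula with the function $(z+\varepsilon)\log(z+\varepsilon)$ to the martingales
\eqref{fkk}, and let $\varepsilon\downarrow0$. This gives
\begin{equation}\label{ito}
\E\Ent_A(\pi_0)-\E\Ent_A(\pi_t)=\frac12\,\E\int_0^t\sum_vu_vJ_{\pi_s}(A,v)\,ds .
\end{equation}
If $w$ is the vertex of $A$ nearest to $v$, then
$J_\pi(A,v)=J_\pi(w,v)\le q\,s_\pi(w,v)^2$. So the sums are bounded.

The vertex $o$ is the endpoint nearest to $v$ of $d-1$ edges if $v\ne o$, and of $d$
edges if $v=o$. By invariance,
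\[
\frac d2\,\E\sum_vu_vJ_{\pi_s}(\{o,o'\},v)
=(d-1)\,\E\sum_vu_vJ_{\pi_s}(o,v)+\E\big[u_oJ_{\pi_s}(o,o)\big].
\]
In stage $j$ the last term equals $\beta(j,s)$. Hence
$\E\mathcal B(\pi^j_0)-\E\mathcal B(\pi^j_t)=\frac12\int_0^t\beta(j,s)\,ds$. By
martingale convergence $\pi^j_t\to\pi^{j+1}_0$ as $t\to\infty$. Also $\pi^1_0=\mu$,
and $\E\mathcal B(\pi^j_0)\to0$ by \eqref{geom}. Summing over $j$ completes the proof.
\end{proof}

\subsection{Computations for the hard-core chain}
From now on $X$ is the chain \eqref{hc}. Then $\psi(1,1)=0$ and
$\psi(0,1)/\psi(0,0)=(1-\alpha)/(1-2\alpha)$. For $\eta\in\mathcal P(\{0,1\})$ put
\[
y(\eta)=\frac{\psi(0,1)\eta(1)}{\psi\eta(0)}\in[0,1],\qquad
x(\eta)=-\log\big(1-y(\eta)\big)\in[0,\infty].
\]
The definitions of $\kappa$ and $\Phi$, together with \eqref{fug}, give
\begin{equation}\label{rec}
\kappa(\eta)\le y(\eta),\qquad
\frac{y(\eta)}{1-y(\eta)}=\lambda\prod_{i=1}^k\big(1-y(\eta_i)\big)
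\quad\text{if }\eta=\Phi(\eta_1,\dots,\eta_k).
\end{equation}
We first construct a potential at the limiting fugacity
$\lambda_*=\lks{\min(d,6)}$. For $x>0$ write
\[
y=y(x)=1-e^{-x},\qquad \Lambda(x)=\log\lambda_*-\log(e^x-1).
\]
Note that $y'=1-y$ and $\Lambda'=-1/y$.

\begin{lemma}\label{pot}
There is a continuous function $g:[0,\infty)\to[0,\infty)$ such that
$g(x+s)\ge g(x)+s/2$ for $x,s\ge0$, and
\begin{equation}\label{crit}
y(x)^2\sum_{i=1}^kg(x_i)\le g(x)\qquad\text{whenever }x>0,\ x_i\ge0,\
\sum_{i=1}^kx_i=\Lambda(x).
\end{equation}
\end{lemma}
\begin{proof}
Let $l=\min(k,5)$, $y_*=l^{-1/2}$ and $x_*=-\log(1-y_*)$. By \eqref{ks},
$\Lambda(x_*)=lx_*$. Define
\[
\omega(y)=\frac{y(1+y)}{2(1-y)}+\log(1-y),\qquad c=\omega(y_*),\qquad
G(x)=\frac{x+c}{y^2}-\Lambda(x)-lc .
\]
Direct computation gives
\begin{equation}\label{Gd}
G(x_*)=0,\qquad G'(x)=\frac{2(1-y)}{y^3}\big(\omega(y)-c\big),\qquad
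\omega'(y)=\frac{4y-1-y^2}{2(1-y)^2}.
\end{equation}
Thus $\omega$ starts from $\omega(0)=0$, decreases on $[0,2-\sqrt3]$, and increases
afterwards.

\smallskip\noindent(1) \emph{The case $k\le4$.} Here $y_*\ge\frac12$, so
$c\ge\omega(\frac12)=\frac34-\log2>0$. Therefore $\omega-c$ is negative on $(0,y_*)$
and positive on $(y_*,1)$. By \eqref{Gd}, $G\ge0$. This is \eqref{crit} for
$g(x)=x+c$.

\smallskip\noindent(2) \emph{The case $k\ge5$.} Now $c$ is slightly negative. Put
$\varepsilon=-c$, $\delta=0.04$ and $b=0.65$. We shall use the values
\begin{equation}\label{num}
\begin{gathered}
0.007<\varepsilon<0.008,\qquad \log\lambda_*<2.76,\qquad \omega(y(0.05))<-0.02,\\
2.840<\Lambda(b)<2.841,\qquad y(b)>0.477 .
\end{gathered}
\end{equation}
Define
\[
g(x)=\max\big\{x/2,\ x-\varepsilon-\delta(x-b)^+\big\}.
\]
Its slopes are at least $\frac12$, and $0\le g(x)\le x$. If $g(x_i)>x_i/2$, then
$g(x_i)$ is at most $x_i-\varepsilon$ and also at most
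$(1-\delta)x_i+\delta b-\varepsilon$, where $\delta b-\varepsilon>0$. According as
there are at least five or at most four such indices, we use the first or the second
bound. With $z=\sum_ix_i$ this yields
\[
\sum_ig(x_i)\le U(z):=\max\big\{z-5\varepsilon,\ (1-\delta)z+4(\delta b-\varepsilon)\big\}.
\]
The first entry is the larger one when $\delta(z-4b)\ge\varepsilon$. By \eqref{num}
this is so for all $z\ge\Lambda(b)$. We check \eqref{crit} in three ranges.

\smallskip\noindent$\bullet$ For $x\le0.05$ we have $y\le x$ and
$x\Lambda(x)\le x(2.76-\log x)<\frac12$. Hence
$y^2\sum_ig(x_i)\le x^2\Lambda(x)\le x/2\le g(x)$.

\smallskip\noindent$\bullet$ For $0.05\le x\le b$ we use $\omega(y(0.05))<c$. By
\eqref{Gd}, $G$ decreases on $[0.05,x_*]$ and increases afterwards, so $G(x)\ge0$.
Since $\Lambda(x)\ge\Lambda(b)$,
\[
y^2U(\Lambda(x))=y^2(\Lambda(x)-5\varepsilon)\le x-\varepsilon\le g(x).
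\]

\noindent$\bullet$ For $x\ge b$ with $\Lambda(x)\ge0$, put
$G_1(x)=x-\varepsilon-\delta(x-b)-y^2U(\Lambda(x))$. The preceding case gives
$G_1(b)\ge0$. We have $U'\ge1-\delta$ and
$0\le U(\Lambda(x))\le\Lambda(b)-5\varepsilon<2.806$. Therefore, almost everywhere,
\[
G_1'=1-\delta+y\,U'(\Lambda)-2y(1-y)U(\Lambda)\ge0.96\cdot1.477-\tfrac12\cdot2.806>0 .
\]
So $G_1\ge0$ in this range, and \eqref{crit} follows.
\end{proof}

\begin{proposition}\label{hcH}
The hard-core chain satisfies Assumption (H) if $\lambda<\lambda_*$.
\end{proposition}
\begin{proof}
Put $s=\log(\lambda_*/\lambda)>0$ and
\[
\varphi(\eta)=1+\frac{2k}{s}\,g\big(\min\{x(\eta),\log(1+\lambda)\}\big),
\qquad C_0=\sup\varphi\in(1,\infty).
\]
Let $\eta=\Phi(\eta_1,\dots,\eta_k)$, $x=x(\eta)$ and $x_i=x(\eta_i)$. If some $x_i$
is infinite, then $\kappa(\eta)=0$ by \eqref{rec}. Otherwise \eqref{rec} gives
$0<x\le\log(1+\lambda)$ and $s+\sum_ix_i=\Lambda(x)$. Applying Lemma \ref{pot} to
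$x_1+s,x_2,\dots,x_k$, we obtain
\[
\kappa(\eta)^2\sum_i\varphi(\eta_i)\le\frac{2k}{s}\,y^2\Big(\frac s2+\sum_ig(x_i)\Big)
\le\frac{2k}{s}\,g(x)=\varphi(\eta)-1\le\Big(1-\frac1{C_0}\Big)\varphi(\eta).\qedhere
\]
\end{proof}

\subsection{The thresholds}
For the negative statements we use three published results.
\begin{itemize}
\item In a real-valued factor of iid with finite nonzero variance, the correlation
at distance $n$ is at most $(n+1-2n/d)k^{-n/2}$ in absolute value \cite{BSV}.
\item Non-reconstruction fails if a nontrivial eigenvalue $\vartheta$ of $M$
satisfies $k\vartheta^2>1$ \cite{KS}.
\item For every $\varepsilon>0$ and all large $d$, every factor of iid independent
set has density at most $(1+\varepsilon)(\log d)/d$ \cite{RV}.
\end{itemize}

\begin{theorem}\label{main}
Let $X$ be the hard-core chain on the $d$-regular tree, with density $\alpha$ and
fugacity $\lambda$.

\noindent{\rm(i)} Let $d\in\{3,4,5,6\}$. If $\lambda<\lks d$, then $X$ is a factor of
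iid and non-reconstruction holds. If $\lambda>\lks d$, both properties fail.

\noindent{\rm(ii)} Both properties hold for every $d\ge3$ if
$\lambda<\lks6=15.67\ldots$. No larger constant works for all $d$.

\noindent{\rm(iii)} For every $\varepsilon>0$ and all large $d$, $X$ is a factor of iid
if $\alpha\le(\log d-\log\log d)/d$, and is not one if
$\alpha>(1+\varepsilon)(\log d)/d$.
\end{theorem}
\begin{proof}
The positive statements in (i) and (ii) follow from Theorem \ref{general} and
Proposition \ref{hcH}. The correlation of $X$ at distance $n$ is $\vartheta^n$, where
$\vartheta=-\alpha/(1-\alpha)$, and $k\vartheta^2>1$ is equivalent to
$\lambda>\lks d$. So the first two cited results give the negative statement in (i).
Its case $d=6$ shows that the constant in (ii) is optimal.

For $\alpha=(\log d-\log\log d)/d$, formula \eqref{fug} gives
$\lambda=(1+o(1))\alpha e^{\alpha d}=1+o(1)$. Thus (ii) applies to this density and to
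all smaller ones. The last statement is the third cited result.
\end{proof}

\subsection{Random regular graphs}
For a finite graph $G$, the hard-core measure $\mu_G$ gives each independent set
$\sigma$ the probability $\lambda^{|\sigma|}/\mathcal Z_G$. A sequence of $d$-regular
graphs $G_n$ on $n$ vertices is \emph{locally tree-like} if, for every $\rho$, all but
$o(n)$ of its balls of radius $\rho$ are trees. A local function can be evaluated at
the centre of each such ball, and we give it the value $0$ elsewhere. A \emph{local
algorithm} does this with iid labels and with a radius independent of $n$.

Sampling in the averaged sense used below was obtained by stochastic localization for
the Sherrington--Kirkpatrick model in \cite{EMS}. Step 2 of our proof is the planting
argument of \cite{AC}, and Step 3 is an area argument in the spirit of \cite{MMU}.

\begin{theorem}\label{rrg}
Let $\lambda<\lks{\min(d,6)}$.

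\noindent{\rm(i)} Every locally tree-like sequence of $d$-regular graphs satisfies
\[
\liminf_{n\to\infty}n^{-1}\log\mathcal Z_{G_n}\ge h+\alpha\log\lambda .
\]
{\rm(ii)} If $G_n$ is a uniform random $d$-regular graph, then
$n^{-1}\log\mathcal Z_{G_n}\to h+\alpha\log\lambda$ in probability. Moreover, for every
$\varepsilon>0$ there is a local algorithm producing independent sets with the
following property. With probability tending to one over $G_n$, its output can be
coupled with a sample of $\mu_{G_n}$ so that they differ at no more than
$\varepsilon n$ vertices in expectation.
\end{theorem}
\begin{proof}
By Theorem \ref{general} there are $\{0,1\}$-valued local functions $\widetilde X_o$
of $\xi$ with $\PP(\widetilde X_o\ne X_o)$ arbitrarily small. After deleting both
endpoints of every occupied edge, we may assume that they always produce independent
sets. The sets $E_j$ are defined on a finite graph by the same rule as on $\T$, and
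\eqref{geom} remains true.

\smallskip\noindent\textbf{Step 1: the lower bound.} Fix $j_0$ and $T$. Put
$\widetilde m^{j,o}_t=\E[m^{j,o}_{t'}\mid\xi|_{B_\rho}]$, where $t'$ is $t$ rounded
down to a multiple of $1/\rho$. This bounded local function tends to $m^{j,o}_t$ in
$L^2$ as $\rho\to\infty$. By Theorem \ref{strong} and independence, it depends only on
$\zeta$, on $I^1,\dots,I^{j-1}$, and on $I^j$ up to time $t$.

Give $G_n$ iid labels with the law of $\xi_o$. For each deterministic configuration
$z$, the exponential
\[
N_z=\exp\sum_{j\le j_0}\sum_vu^j_v\Big(\int_0^T(\e_{z_v}-\widetilde m^{j,v}_t)\cdot dI^{j,v}_t
-\frac12\int_0^T|\e_{z_v}-\widetilde m^{j,v}_t|^2dt\Big)
\]
has mean one, as we see by conditioning stage by stage. Let $\nu$ be the law of
$\widetilde X$. Jensen's inequality gives
$\E\log\big(\nu(\widetilde X)N_{\widetilde X}\big)\le\log\sum_z\nu(z)\E N_z=0$. The
integrals of $\widetilde m$ against $dI$ have mean zero, and therefore
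\[
\Ent(\nu)\ge\sum_{j\le j_0}\sum_v\E\Big[u^j_v\Big(\e_{\widetilde X_v}\cdot I^{j,v}_T
-\frac12\int_0^T|\e_{\widetilde X_v}-\widetilde m^{j,v}_t|^2dt\Big)\Big].
\]
After division by $n$, the right side converges to the corresponding expectation at
the root of $\T$. On the tree, \eqref{obs} and \eqref{inn} give
$\E[u^j_o\,\e_{X_o}\cdot I^{j,o}_T]=\int_0^T\beta(j,t)\,dt$. Hence, as the local
approximations improve, the limit tends to
$\frac12\sum_{j\le j_0}\int_0^T\beta(j,t)\,dt$. This is arbitrarily close to $h$ by
Proposition \ref{entropy}. Now (i) follows from the variational inequality
$\log\mathcal Z_{G_n}\ge\Ent(\nu)+\E|\widetilde X|\log\lambda$.

\smallskip\noindent\textbf{Step 2: the local limit of $\mu_{G_n}$.} We work in the
configuration model. Conditioning on simplicity multiplies expectations by at most a
constant, and the graphs are locally tree-like in probability. By Stirling's formula,
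the expected number of independent sets of size $an$ is at most $n^Ce^{nh(a)}$, where
\[
h(a)=-a\log a+(d-1)(1-a)\log(1-a)-\tfrac d2(1-2a)\log(1-2a).
\]
Here $h(\alpha)=h$ and $h'(a)=-\log\lambda(a)$. So $h(a)+a\log\lambda$ has its unique
maximum at $\alpha$. Markov's inequality and (i) prove the convergence of
$n^{-1}\log\mathcal Z_{G_n}$.

Fix a radius and a tolerance. Call an independent set \emph{bad} if the empirical law
of its marked balls differs from the law of $X$ on that ball by more than the
tolerance. Condition on a given set of size $an$ being independent. The pairing is
then obtained from a uniform ordering of the half-edges outside the set: the first
$dan$ are joined to the set, and the others are paired consecutively. Exploring a
ball shows that the mean empirical law is asymptotically that of the chain with
density $a$. A transposition changes the empirical law by $O(1/n)$. By the bounded
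differences inequality for permutations \cite{McD}, the set is bad with exponentially
small probability, uniformly for $a$ near $\alpha$.

The other values of $a$ have a strictly smaller exponent. So the expected total weight
of bad sets is at most $e^{n(h+\alpha\log\lambda-c')}$ for some $c'>0$ and large $n$.
By Markov's inequality and (i), their $\mu_{G_n}$-measure tends to zero in probability.
Passing to almost surely convergent subsequences, it remains to treat a deterministic
locally tree-like sequence with the following two properties. For
$\sigma\sim\mu_{G_n}$, the marked ball about a uniform vertex converges in law to that
of $X$, and
\[
n^{-1}\Ent(\mu_{G_n})=n^{-1}\big(\log\mathcal Z_{G_n}-\E|\sigma|\log\lambda\big)\to h .
\]

\smallskip\noindent\textbf{Step 3: the coupling.} Run the observation stages on $G_n$
with the signal $\sigma$. Let $\widehat m^{j,v}$ and $\widehat I^{j,v}$ be the exact
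conditional means and innovations on $G_n$. As in Theorem \ref{general}, the labels
$\widehat\xi_v=(\zeta^j_v,\widehat I^{j,v})_{j\ge1}$ are iid with the law of $\xi_o$.
Put
\[
\beta_n(j,t)=\frac1n\sum_v\E\big[u^j_v|\e_{\sigma_v}-\widehat m^{j,v}_t|^2\big].
\]
The computation \eqref{ito}, with $A$ the whole graph, gives
\begin{equation}\label{area}
\sum_j\int_0^\infty\beta_n(j,t)\,dt=\frac2n\Ent(\mu_{G_n})
\longrightarrow2h=\sum_j\int_0^\infty\beta(j,t)\,dt .
\end{equation}
On $\T$, let $m^{j,o,\rho}_t$ be the conditional mean of $\e_{X_o}$ given the
restriction of $(Z^j,Y^j_t)$ to $B_\rho$. Define $\beta^\rho$ from it as $\beta$ was
defined from $m^{j,o}_t$. Then $\beta^\rho\downarrow\beta$. Evaluate this local
function of the observations on $G_n$. By orthogonality and local convergence,
\begin{equation}\label{pyth}
\beta_n(j,t)+\frac1n\sum_v\E\big[u^j_v|\widehat m^{j,v}_t-m^{j,v,\rho}_t|^2\big]
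\longrightarrow\beta^\rho(j,t).
\end{equation}
In particular $\limsup_n\beta_n\le\beta$. By \eqref{geom} and \eqref{err} the
$\beta_n$ have a common integrable majorant. So \eqref{area} forces
$\beta_n\to\beta$ in $L^1$. Returning to \eqref{pyth}, we get for all $j$ and $T$
\[
\lim_{\rho\to\infty}\limsup_{n\to\infty}\frac1n\sum_v
\E\int_0^Tu^j_v|\widehat m^{j,v}_t-m^{j,v,\rho}_t|^2dt=0 .
\]
Thus $\widehat I^{j,v}$ on $G_n$ and $I^{j,v}$ on $\T$ are approximated, locally
uniformly in time, by the same local functions
$Y^{j,v}-u^j_v\int_0^\cdot m^{j,v,\rho}_t\,dt$. Consequently
$(\sigma,\widehat\xi)$, seen from a uniform vertex, converges in law to $(X,\xi)$.

The law of the labels in a ball which is a tree does not depend on $n$. By Lusin's
theorem, the convergence therefore extends to measurable local functions of the
labels. Hence
\[
\frac1n\sum_v\PP\big(\widetilde X_v(\widehat\xi)\ne\sigma_v\big)
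\longrightarrow\PP(\widetilde X_o\ne X_o),
\]
which is less than $\varepsilon$ for a suitable $\widetilde X$. This is the required
coupling.
\end{proof}

\begin{remark}
Theorem \ref{rrg} includes the uniform measure on independent sets, $\lambda=1$, in
every degree. For large $d$ it reaches density $(1-o(1))(\log d)/d$. This is twice the
density covered by \cite{CCCYZ}, and by \cite{RV} it is asymptotically optimal for local
algorithms. On the other hand, \cite{CCCYZ} gives sampling in total variation, which is
stronger than the approximation proved here.
\end{remark}

\section{Appendix}
For comparison we consider chains with $\psi>0$, for which a constant potential already
gives a result. Put
\[
\Delta_\psi=\max_{a,a',b,b'}\log\frac{\psi(a,b)\psi(a',b')}{\psi(a,b')\psi(a',b)} .
\]

\begin{corollary}
If $k\tanh^2(\Delta_\psi/4)<1$, then the chain is a factor of iid.
\end{corollary}
\begin{proof}
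We may assume $\Delta_\psi>0$. The likelihood ratio of the two laws in the definition
of $\kappa(\eta)$ has mean one and takes values in an interval $[z,ze^{\Delta_\psi}]$.
By convexity, their total variation distance is at most
\[
\frac{(1-z)(ze^{\Delta_\psi}-1)}{z(e^{\Delta_\psi}-1)}\le\tanh(\Delta_\psi/4).
\]
So (H) holds with $\varphi\equiv1$, and Theorem \ref{general} applies.
\end{proof}

For the $q$-state Potts chain, $\psi(a,b)\propto\exp(\tau\mathbf 1_{\{a=b\}})$, the
condition reads $k\tanh^2(\tau/2)<1$. The necessary condition is $k\vartheta^2\le1$
with $\vartheta=(e^\tau-1)/(e^\tau+q-1)$. For fixed $q$ and either sign of $\tau$, both
bounds on $|\tau|$ are of order $d^{-1/2}$. For $q=2$ they agree except at the critical
point. For the hard-core chain $\Delta_\psi$ is infinite, which is why we used sparse
controls and the potential of Lemma \ref{pot}.

\end{document}
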